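\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}

\title{Amplification and a sub-Weyl bound for $GL(2)$ $L$-functions in the depth aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a cuspidal newform and let $\chi$ be a Dirichlet character whose conductor $q$ is a power of a fixed odd prime. We prove that $L(\frac12,\chi\otimes f)\ll q^{\frac13-\frac1{165}+\epsilon}$. An amplified pre-trace inequality reduces this to a trilinear estimate, which we obtain by counting closed walks in a Heisenberg group.
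\end{abstract}

\tableofcontents

\section{Introduction}

This paper gives a power saving over the Weyl bound for twists of a cusp form by characters of prime power conductor. We first describe the background.

Let $f$ be a fixed cuspidal newform and let $\chi$ be a Dirichlet character of conductor $q$. The convexity bound for $L(\frac12,\chi\otimes f)$ is $q^{1/2+\epsilon}$, whereas the Lindel\"of conjecture predicts $q^{\epsilon}$. The traditional landmarks in between are the Burgess exponent $\frac38$, see \cite{By,BH}, and the Weyl exponent $\frac13$. The depth aspect, where $q=l^n$ for a fixed prime $l$, behaves much like the $t$-aspect.

In degree one the Weyl exponent has been passed in both aspects, for instance by Bourgain \cite{Bo} and Mili\'cevi\'c \cite{Mi}. In degree two it was reached by Good \cite{Go} in the $t$-aspect and by Blomer and Mili\'cevi\'c \cite{BM} in the depth aspect; see also \cite{MS}. Assing \cite{As} extended the latter result to newforms of any level $N$ and any central character. He proved
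\begin{equation}\label{eq:assing}
L(\tfrac12+it,\chi\otimes f)\ll_{f,\epsilon}(1+\abs t)^{\frac52}l^{\frac76+(\frac13+\epsilon)n}
\end{equation}
for $(l,2N)=1$ and $n\geq5$. For holomorphic forms Gao, Luo and Qi \cite{GLQ} obtained the Weyl exponent in $q$ and $t$ simultaneously. More recently Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} announced the exponent $\frac13-\frac1{174}$ in the $t$-aspect for forms of full level. We do not use their work. Our main result lowers the exponent in \eqref{eq:assing} to $\frac{18}{55}=\frac13-\frac1{165}$.

\begin{theorem}\label{th:1}
Let $f$ be a cuspidal holomorphic or Maa\ss\ newform of arbitrary level and central character. Let $l$ be an odd prime, which may divide the level, and let $\chi$ be a Dirichlet character of conductor $l^n$. Then
\[
L(\tfrac12+it,\chi\otimes f)\ll_{f,l,\epsilon}(1+\abs t)^{2}\,l^{(\frac13-\frac1{165}+\epsilon)n}.
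\]
\end{theorem}

We deduce this from an estimate for smooth sums of any length.

\begin{theorem}\label{th:2}
Let $\pi$ be a cuspidal automorphic representation of $GL_2(\A)$ with central character of finite order, and let $l$ and $\chi$ be as above. Let $Z\geq1$ and let $F$ be a smooth function supported in $[1,2]$ with $F^{(j)}\ll_jZ^j$. Then, for all $M\geq1$,
\[
S:=\sum_{m\geq1}\lambda_\pi(m)\chi(m)F\left(\frac mM\right)\ll_{\pi,l,\epsilon}Z^2M^{\frac12}l^{(\frac{18}{55}+\epsilon)n}.
\]
\end{theorem}

The proofs in \cite{BM,As} rest on a Farey dissection and Vorono\"i summation. We instead amplify $\pi$, in the manner of \cite{DFI,By,BH}, inside a family whose level is a power of $l$ well below $q$. This is done in Section~\ref{sec:trace} through a relative pre-trace inequality of the kind used by Nelson \cite{Ne}. The geometric side is a trilinear form in which the amplifier supplies a short variable. In Section~\ref{sec:app} we find cancellation in this form for arbitrary coefficients.

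Several known ideas enter that section. The induction in Lemma~\ref{lm:area} is modelled on the high-low method of Guth, Maldague and Wang \cite{GMW}, with the row and column square functions familiar from non-commutative Khintchine inequalities \cite{PX}. Lemma~\ref{lm:pairs} combines C\'ordoba--Fefferman biorthogonality with the iteration of Pramanik and Seeger \cite{PS}. Lemma~\ref{lm:abelian} uses a translation argument in the spirit of Robert and Sargos \cite{RS}, together with an $l$-adic form of the eighth moment estimate of Bombieri and Iwaniec \cite{BI}.

Our theorems fall well short of the Lindel\"of conjecture, and the exponent $\frac{18}{55}$ is surely not optimal. Unlike \eqref{eq:assing} they are not explicit in $l$, so they give nothing when $n$ is fixed and $l$ grows. We have also not tried to optimize the dependence on $t$.

\subsection{Notation and prerequisites}

Put $q=l^n$. Implied constants may depend on $\pi$, $l$, $\epsilon$ and the constants in the bounds for $F^{(j)}$. For bounded $n$ both theorems follow from the convexity bound, so we assume that $n$ is large. We fix powers $P$ and $R_0$ of $l$, with $P$ a square, such that $P\asymp q^{4/55}$ and $R_0\asymp q^{13/55}$. Set
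\[
V=P^{\frac32},\qquad Y=V^2=P^3,\qquad Q=q/R_0 .
\]
Then
\begin{equation}\label{eq:par}
q\asymp R_0^3P^4,\qquad V^5\asymp R_0^2P,\qquad Q/V\asymp q^{\frac{36}{55}}.
\end{equation}

The standard additive character of $\Q_l$ is $\psi_l$, and $d^\times y$ gives $\Z_l^\times$ volume one. We view $\chi$ as a character of $\Z_l^\times$, extended by zero to $\Z_l$. There is a unit $\alpha_\chi$ such that
\begin{equation}\label{eq:log}
\chi(1+x)=\psi_l\left(\alpha_\chi q^{-1}\log_l(1+x)\right)\qquad(x\in l\Z_l).
\end{equation}
We write $\mathbf a(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$ and $\mathbf n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. The central character of $\pi$ is $\omega$ and its conductor is $N_0l^\nu$ with $l\nmid N_0$.

Let $\mathcal H$ be a finite group. For $A\in\C[\mathcal H]$ let $\tau(A)$ be the coefficient of the identity, and put $\|A\|_p^p=\tau((A^*A)^{p/2})$. These are the normalized Schatten norms in the regular representation. They obey H\"older's inequality and Riesz--Thorin interpolation, see \cite{PX}. We need three further standard facts.
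\begin{itemize}
\item[(a)] If $0\leq A\leq A'$ coefficient by coefficient and $p$ is even, then $\|A\|_p\leq\|A'\|_p$.
\item[(b)] All coefficients of a positive semidefinite $A$ are bounded by $\tau(A)$. For example, a symmetric system of equations has at least as many solutions as any inhomogeneous version of it.
\item[(c)] Deleting the coefficients outside a coset of a subgroup is a contraction for every $\|\cdot\|_p$.
\end{itemize}

Finally we recall the $l$-adic version of the Bourgain--Demeter decoupling theorem for the parabola \cite{Wo,GLY}. Let $\Lambda$ be a power of $l$. Consider $g(u,v)=\sum_jc_je((uj+vj^2)/\Lambda^2)$ on $(\Z/\Lambda^2\Z)^2$, and let $g_a$ be the part of the sum with $j\equiv a\bmod\Lambda$. Then
\begin{equation}\label{eq:dec}
\|g\|_6\ll\Lambda^\epsilon\Big(\sum_{a\bmod\Lambda}\|g_a\|_6^2\Big)^{\frac12}.
\end{equation}
We use it in the following form.

\begin{lemma}\label{lm:dec}
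Let $p\in\{6,8\}$, and let $\mathbf v$ and $\mathbf w$ be maps from finite sets $\mathcal X$ and $\mathcal Y$ to an abelian group. Consider the solutions of
\[
\sum_{i=1}^p(-1)^i\mathbf v(x_i)=\mathbf w(y)-\mathbf w(y')\qquad(x_i\in\mathcal X,\ y,y'\in\mathcal Y).
\]
Suppose that, for some $j\colon\mathcal X\to\Z_l$, all of them satisfy
\[
\sum(-1)^ij(x_i)\equiv\sum(-1)^ij(x_i)^2\equiv0\bmod\Lambda^2 .
\]
Then their number is $O(\Lambda^{p-3+\epsilon})$ times the largest number of solutions with all $j(x_i)$ in one given class modulo $\Lambda$.
\end{lemma}
\begin{proof}
The admissible frequencies of $g_a$ form a coset of a subgroup. By (c) we may interpolate \eqref{eq:dec} with the trivial $L^\infty$ bound. This gives $\|g\|_p^p\ll\Lambda^{p-4+\epsilon}\sum_a\|g_a\|_p^p$ for $p\geq6$. Now detect the equation and the two redundant congruences by characters, and apply this inequality to the average that detects the congruences.
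\end{proof}

\section{An amplified pre-trace inequality}\label{sec:trace}

In this section we bound $S$ by a trilinear form. The outcome is Proposition~\ref{pr:summary}.

Put $\Theta=qZ/M$. If $\Theta>q^{1/2}$, then Theorem~\ref{th:2} follows from the Rankin--Selberg bound $S\ll M$. If $\Theta<q^{-1/2}$, it follows from $S\ll q^{1+\epsilon}Z^{2+\epsilon}$, which is obtained by Mellin inversion on the line $\Re s=0$. We therefore assume
\begin{equation}\label{eq:theta}
q^{-\frac12}\leq\Theta\leq q^{\frac12}.
\end{equation}

For $y\in\Z_l^\times$ let $g_y\in GL_2(\A)$ have the component $\mathbf a(y)\mathbf n(1/q)$ at $l$, the component $\mathbf a(Z/M)$ at $\infty$, and trivial components elsewhere. Define
\[
\mathcal P(\phi)=\int_{\Z_l^\times}\phi(g_y)\overline\chi(y)\,d^\times y.
\]
Let $\xi$ be a function on $GL_2(\A)$ that transforms by $\overline\omega$ under the centre and is square integrable and compactly supported modulo the centre. Its automorphic kernel is $K_\xi(g,g')=\sum_{\gamma\in PGL_2(\Q)}\xi(g^{-1}\gamma g')$.

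\begin{lemma}\label{lm:basic}
For smooth $\phi\in\pi$ we have
\[
\abs{\mathcal P(\pi(\xi)\phi)}^2\leq\|\phi\|^2\int_{\Z_l^\times}\int_{\Z_l^\times}\overline\chi(y_1)\chi(y_2)K_{\xi*\xi^*}(g_{y_1},g_{y_2})\,d^\times y_1\,d^\times y_2 .
\]
\end{lemma}
\begin{proof}
By unfolding, $\mathcal P(\pi(\xi)\phi)$ is the integral of $\phi$ against $\int\overline\chi(y)K_\xi(g_y,\cdot)\,d^\times y$. Apply the Cauchy--Schwarz inequality and unfold again.
\end{proof}

\subsection{Choosing the vector and the test function}

We take $\phi\in\pi$ to be the normalized new vector at all finite places, with the convention that it is fixed by $\mathbf a(\Z_p^\times)$. At $\infty$ we take the vector $(y/Z)^{1/2}F(y/Z)$ of the Kirillov model. The Whittaker expansion gives
\[
\mathcal P(\phi)=M^{-\frac12}S\int_{\Z_l^\times}\psi_l(y/q)\overline\chi(y)\,d^\times y,
\]
and the Gau\ss\ sum on the right has size $\asymp q^{-1/2}$.

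Let $X_1,X_2,X_3$ be a basis of $\mathfrak{sl}_2(\R)$ and put $\mathcal D=1-\sum X_i^2$. In the Kirillov model the standard basis acts by multiples of $y$, of $y\partial_y$, and of $y^{-1}$ times a quadratic polynomial in $y\partial_y$. Hence $\|\phi\|+\|\mathcal D\phi\|\ll Z^2$.

Cutting off a local fundamental solution of the elliptic operator $\mathcal D$ gives compactly supported functions $\xi_1,\xi_2$ on $SL_2(\R)$ such that
\[
\phi=\pi(\xi_1)\mathcal D\phi+\pi(\xi_2)\phi .
\]
Here $\xi_2$ is smooth and $\xi_1$ lies in the Sobolev space $H^s$ for all $s<\frac12$. Right convolution by $\xi_1^*$ is a parametrix for $\mathcal D$, so $\xi_1*\xi_1^*\in H^s$ for all $s<\frac52$. We average $\xi_1,\xi_2$ over $\pm1$ against $\omega_\infty$. We then regard them as functions on $GL_2(\R)$ that are invariant under positive scalars and vanish for negative determinant.

Next let $T_k$ be the Hecke operators, normalized by $T_k\phi=\lambda_\pi(k)\phi$. Our amplifier is $\sum_pc_pT_p$, where $p$ runs over the primes in $[V/2,V]$, $\abs{c_p}=1$ and $c_p\lambda_\pi(p)\geq0$. Its eigenvalue on $\phi$ is
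\[
\sum_p\abs{\lambda_\pi(p)}\gg V^{1-\epsilon}.
\]
This follows by H\"older's inequality from two standard facts. One is the Rankin--Selberg prime number theorem $\sum_{p\leq x}\abs{\lambda_\pi(p)}^2\log p\sim x$. The other is the bound $\sum_{p\leq x}\abs{\lambda_\pi(p)}^4\ll x^{1+\epsilon}$, which comes from the adjoint lift \cite{GJ}. By the Hecke relations, the amplifier times its adjoint is $\sum_kx_kT_k$, where $x_1\ll V$. The other $x_k$ are bounded, and they vanish unless $Y/4\leq k\leq Y$ and $(k,N_0l)=1$.

At the places dividing $N_0l$ we use the idempotent attached to the character $\omega$ of $K_0(N_0Q)$. It fixes $\phi$ and has size $\asymp Q$ on its support. We now apply Lemma~\ref{lm:basic} twice: to $\mathcal D\phi$ with archimedean test function $\xi_1$, and to $\phi$ with $\xi_2$.

\subsection{Computing the geometric side}

A class $\gamma$ that contributes through $T_k$ has a representative
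\[
\gamma=\begin{pmatrix}a&b/q\\cq&d\end{pmatrix},\qquad a,b,c,d\in\Z[1/l],\quad N_0\mid c,\quad ad-bc=k,
\]
which is unique up to sign. The $l$-component of $g_{y_1}^{-1}\gamma g_y$ is
\[
\begin{pmatrix}ay/y_1-cy&q^{-1}\left((ay+b)/y_1-cy-d\right)\\cqy&cy+d\end{pmatrix}.
\]
Its determinant is a unit. So it lies in $K_0(Q)$ exactly when $\abs c_l\leq R_0$, $cy+d\in\Z_l^\times$ and $y_1\equiv(ay+b)/(cy+d)\bmod q$. Integrating over $y_1$ we obtain
\begin{equation}\label{eq:geom}
\abs S^2\ll q^\epsilon Z^4M\frac Q{V^2}\bigg|\sum_k\frac{x_k}{\sqrt k}\sum_\gamma\theta(d)\,\Phi\begin{pmatrix}a&b/\Theta\\c\Theta&d\end{pmatrix}I(\gamma)\bigg| .
\end{equation}
Here $\Phi$ is one of the two functions $\xi_i*\xi_i^*$, and $\theta=\prod_{p\mid N_0}\overline\omega_p$. Moreover
\[
I(\gamma)=\int\overline\omega_l(cy+d)\,\chi\left(\frac{y(cy+d)}{ay+b}\right)d^\times y,
\]
taken over those $y$ for which $y$, $ay+b$ and $cy+d$ are $l$-adic units.

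We sort the terms by $R=\max(1,\abs c_l)\leq R_0$. Note that $a(cy+d)-c(ay+b)=k$. Hence $I(\gamma)$ vanishes unless either $R=1$ and $a,b,c,d\in\Z$, or $R>1$ and all of $a,b,c,d$ have $l$-adic absolute value $R$.

\subsubsection{The terms with $R=1$}

The terms with $b=c=0$ contribute $O(V)$ to the sum in \eqref{eq:geom}.

Suppose that exactly one of $b,c$ is zero. By \eqref{eq:theta} the other is $O(q^{1/2}V)$, so it is not divisible by $q/l$. The integrand is a constant multiple of $\overline\chi(a+b/y)$ or of $(\chi\overline\omega_l)(cy+d)$. Both characters have conductor $q$, so $I(\gamma)=0$.

If $bc\neq0$, we split $y$ into classes modulo $l^{\lceil n/2\rceil}$. By \eqref{eq:log} only the classes with
\[
acy^2+2bcy+bd\equiv0\bmod l^{\lfloor n/2\rfloor}
\]
survive. This polynomial has discriminant $-4bck$ and $bc\ll k$, so $I(\gamma)\ll(k/q)^{1/2}$. For each $k$ there are $O(k^{1+\epsilon})$ such matrices. They contribute $O(Y^{2+\epsilon}q^{-1/2})=O(1)$ in total.

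\subsubsection{The terms with $R>1$}

We replace $(a,b,c,d)$ by $R^{-1}(a,b,c,d)$. The new entries are integers prime to $l$, and $ad-bc=R^2k$.

\begin{lemma}\label{lm:stat}
We have
\[
I(\gamma)=\frac{\overline\omega_l(d)\chi(-d/a)}{\sqrt{qR}}\sum_{\substack{\rho\in\Z_l^\times\\\rho^2=-k/bc}}\varepsilon(\rho)\,\chi\left(\frac{1+R\rho}{1-R\rho}\right),
\]
where $\varepsilon(\rho)\ll1$. For given $\chi$ and $R$, this factor depends only on $\rho\bmod l^{\nu+1}$.
\end{lemma}
\begin{proof}
Substitute $y=-\frac dc(1-Rw)$ and put $x=k/ad$. Then
\[
I(\gamma)=\frac{\overline\omega_l(d)\chi(-d/a)}R\int_{\Z_l^\times}\overline\omega_l(w)\,\chi\left(\frac{1-Rw}{1-Rx/w}\right)d^\times w .
\]
By \eqref{eq:log} the phase is $\alpha_\chi R/q$ times a Laurent series over $\Z_l$ that is congruent to $x/w-w$ modulo $l$. Its critical points are the roots of $w^2-2Rxw+x$, and they are non-degenerate modulo $l$. These roots are $w=-\rho/(1-R\rho)$ with $\rho^2=-k/bc$. At such a point the argument of $\chi$ is $(1+R\rho)/(1-R\rho)$. By $l$-adic stationary phase, each root contributes the value of the integrand times $(1-l^{-1})^{-1}(R/q)^{1/2}$ times a fourth root of unity that depends on $\rho\bmod l$.
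\end{proof}

For given $R$ and $k$ there are $O(q^\epsilon R^2k)$ matrices. So $k=1$ contributes $O(q^{\epsilon-1/2}VR^{3/2})=O(q^\epsilon V)$. The other $k$ contribute $O(q^{\epsilon-1/2}V^3R^{3/2})$, which is $O(q^\epsilon V)$ for $R\leq q^{31/165}$.

For the remaining terms we separate the variables. The support of $\Phi$ forces $ad,bc\ll R^2Y$, and we keep these conditions. Divide the argument of $\Phi$ by $V$, so that its determinant lies in $[\frac14,1]$, and insert a smooth cutoff in the determinant. We obtain a fixed function in $H^s(\R^4)$ with $s>2$, whose Fourier transform is integrable. By Fourier inversion we may thus replace $\Phi$ by a product of bounded functions of $a$, $b$, $c$ and $d$.

We then collect the terms by $m=-ad$ and $m+R^2k=-bc$. Finally we split $m$ and $k$ into classes modulo $l^{\nu+1}$ and treat the two roots $\rho$ separately, so that $\varepsilon(\rho)$ becomes constant.

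\subsection{Summary}

Let $k_0,m_0$ be integers prime to $l$ such that $k_0m_0$ is a square modulo $l$. Put
\[
\mathcal K=\{1\leq k\leq Y\colon k\equiv k_0\bmod l\},\qquad r_k=(k/k_0)^{\frac12}\in1+l\Z_l .
\]
For $m\equiv m_0\bmod l$ let $\mu(m)$ be a square root of $k_0/m$ whose residue modulo $l$ does not depend on $m$. Both $k\mapsto r_k$ and $\mu$ are $l$-adic isometries. By \eqref{eq:log}, the character value in Lemma~\ref{lm:stat} at $\rho=r_k\mu(m)$ is
\begin{equation}\label{eq:phase}
\mathbf e(k,m)=\psi_l\bigg(\frac{2\alpha_\chi R}q\sum_{i\geq0}\frac{R^{2i}}{2i+1}\left(r_k\mu(m)\right)^{2i+1}\bigg).
\end{equation}
We have proved the following.

\begin{prop}\label{pr:summary}
Assume \eqref{eq:theta}. Then
\[
\abs S^2\ll q^\epsilon Z^4M\frac QV\left(1+\sup\frac{\abs T}{Y\sqrt{qR}}\right),
\]
where
\[
T=\sum_m\sum_{k\in\mathcal K}\alpha(m)\beta(m+R^2k)\kappa(k)\,\mathbf e(k,m+R^2k).
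\]
The supremum is over the powers $R$ of $l$ in $[q^{31/165},R_0]$, over $k_0,m_0,\mu$, and over sequences $\alpha,\beta,\kappa$ bounded by $1$. Here $\alpha$ and $\beta$ are supported on integers $m\equiv m_0\bmod l$ with $\abs m\leq X$, where $X\asymp R^2Y$.
\end{prop}

\section{Application to the subconvexity problem}\label{sec:app}

\subsection{Sketch of proof}

The critical case is $R=R_0$, where we need $T\ll q^\epsilon XY^{2/3}$. We view $T$ as a bilinear form in $\alpha$ and $\beta$. Its matrix is a long band matrix, and the same coefficients $\kappa(k)$ appear all along the band. Three applications of the Cauchy--Schwarz inequality remove $\alpha$ and $\beta$. They leave a sum over closed walks of length eight, averaged over the starting point $m$.

The phase of such a walk is a combination of $\mu(m)$ and $\mu(m)^3$. The first coefficient is an alternating sum of square roots and the second is an area. Both are coordinates of a product in a Heisenberg group. The average over $m$ vanishes unless the first coefficient is $l$-adically small, and it decays like the inverse square root of the second.

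We therefore have to count walks with both coefficients small. We first do this without the area, in Subsection~\ref{sec:ab}. The area is then brought in by an induction over residue classes, in Subsections~\ref{sec:pairs} and~\ref{sec:area}.

\subsection{Reduction to closed walks}

Let $\mathbb H=\Z_l\times\Z_l\times\frac13\Z_l$ with the product
\[
(h,\eta,z)(h',\eta',z')=\left(h+h',\ \eta+\eta',\ z+z'+\tfrac12(h\eta'-\eta h')\right).
\]
Put $W_k=(r_k^2,r_k,-r_k^3/6)$. With $\eta=r_k-r_{k'}$ and $\sigma=r_k+r_{k'}$ one computes
\begin{equation}\label{eq:pairs}
W_kW_{k'}^{-1}=\left(\eta\sigma,\ \eta,\ \frac{\eta^3}{12}-\frac{\eta\sigma^2}4\right),\qquad W_{k'}^{-1}W_k=\left(\eta\sigma,\ \eta,\ -\frac{\eta^3}6\right).
\end{equation}
A \emph{walk} is a sequence of four pairs $(k_i,k_i')\in\mathcal K^2$ with $k_i\neq k_i'$, $k_i\equiv k_i'\bmod P$ and $\sum(k_i-k_i')=0$. For a walk we write
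\begin{equation}\label{eq:walk}
W_{k_1}W_{k_1'}^{-1}\cdots W_{k_4}W_{k_4'}^{-1}=(0,\eta,z).
\end{equation}
Note that $P\mid z$. For powers $Q_2\leq Q_1$ of $l$ let $\mathcal N(Q_1,Q_2)$ be the number of walks with $Q_1\mid\eta$ and $Q_2\mid z$.

\begin{lemma}\label{lm:walks}
Put $E=q/R^3$. Then $\abs T^2\ll q^\epsilon X^2PY(1+\mathcal M^{1/4})$, where
\[
\mathcal M=\frac1{PY^3}\left(1+\frac q{RPX}\right)\max_{P\leq Q_2\leq E}\left(\frac{Q_2}E\right)^{\frac12}\mathcal N\left(\frac{R^2Q_2}l,Q_2\right).
\]
\end{lemma}
\begin{proof}
Define a Hermitian matrix, indexed by all integers congruent to $m_0$ modulo $l$, by
\[
B(m_1,m_2)=\sum\kappa(k)\overline{\kappa(k')}\,\mathbf e(k,m')\overline{\mathbf e(k',m')}.
\]
The sum is over distinct $k,k'\in\mathcal K$ with $k\equiv k'\bmod P$ and $m':=m_1+R^2k=m_2+R^2k'$. Apply the Cauchy--Schwarz inequality in $m'$ and in the class of $k$ modulo $P$. This gives
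\[
\abs T^2\ll XP\left(XY+\abs{\langle B\overline\alpha,\overline\alpha\rangle}\right).
\]
Each row of $B^2$ has $O(Y/P)$ non-zero entries. Two more applications of the Cauchy--Schwarz inequality give
\[
\abs{\langle B\overline\alpha,\overline\alpha\rangle}^4\ll X^2\langle B^2\overline\alpha,\overline\alpha\rangle^2\ll X^3\frac YP\sum_{\abs m\leq X}B^4(m,m).
\]
The function $B^4(m,m)$ is non-negative, and by \eqref{eq:phase} it has period $q/RP$. So the last sum is $O(X+q/RP)$ times its mean value.

Expand $B^4(m,m)$ as a sum over walks and write $\mu=\mu(m)$. Let $(h_i,\eta_i,z_i)=W_{k_i}W_{k_i'}^{-1}$ and $u_i=h_1+\dots+h_{i-1}$. At the $i$th step $m'=m+R^2k_0(u_i+r_{k_i}^2)$, so that
\[
\mu(m')\equiv\mu-\tfrac12R^2(u_i+r_{k_i}^2)\mu^3\bmod R^4 .
\]
Hence, modulo $PR^4/l$, the difference of the two series \eqref{eq:phase} at this step is
\[
\eta_i\mu-\tfrac12R^2\mu^3\left((u_i+r_{k_i}^2)\eta_i-\tfrac23(r_{k_i}^3-r_{k_i'}^3)\right)=\eta_i\mu-\tfrac12R^2\mu^3\left((u_i+\tfrac12h_i)\eta_i+z_i\right).
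\]
The error has no effect, because $PR^5\gg q^{167/165}$. Since $\sum h_i=0$, the last brackets add up to the coordinate $z$ in \eqref{eq:walk}. So a walk contributes to the mean value at most a constant times
\[
\abs{\int\psi_l\left(\frac{\alpha_\chi}E\left(\frac{2\eta}{R^2}\mu-z\mu^3\right)\right)d\mu},
\]
where $\mu$ runs over a class of units modulo $l$.

Let $Q_2=\min(E,\abs z_l^{-1})$. If $R^2Q_2\nmid l\eta$, then the linear term dominates. A measure preserving change of variables removes the cubic term, and the integral vanishes. In any case the phase is linear on classes modulo some $l^j\asymp(E/Q_2)^{1/2}$, and it is stationary on $O(1)$ of these. So the integral is $O((Q_2/E)^{1/2})$. Summing over $Q_2$ gives the lemma.
\end{proof}

The next three subsections prepare the estimate of $\mathcal N(Q_1,Q_2)$. In them we fix $Q_2\leq Q_1$ with $Q_1\geq V^5$, and we work in the group algebra of the finite group
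\[
\mathcal H=\mathbb H/(Q_1\Z_l\times Q_1\Z_l\times Q_2\Z_l).
\]
All bounds are uniform in $Q_1$ and $Q_2$. The letters $D,D',U,K,\Lambda$ denote powers of $l$. For $l\leq D\leq V$, a \emph{$D$-class} is a non-empty intersection $C$ of $\mathcal K$ with a residue class modulo $D$. It has $Y/D$ elements. Put
\[
A_C=\sum_{k\in C}W_k,\qquad J(D)=(D/Y)^4\max_C\|A_C\|_8^8 ,
\]
where the maximum is over all $D$-classes.

\subsection{Counting without the area}\label{sec:ab}

For $\mathbf j\in\Z^8$ we write $N_s=\sum_i(-1)^ij_i^s$.

\begin{lemma}\label{lm:abelian}
We have $J(D)\ll Y^\epsilon V/D$.
\end{lemma}
\begin{proof}
The quantity $\|A_C\|_8^8$ is at most the number of $\mathbf k\in C^8$ with
\begin{equation}\label{eq:absys}
\sum(-1)^ik_i=0,\qquad\sum(-1)^ir_{k_i}\equiv0\bmod V^5 .
\end{equation}
Write $r_k=r+Dj(k)$ on $C$ with a fixed $r$, and apply Lemma~\ref{lm:dec} with $p=8$ and $\Lambda=V/D$. It remains to show that \eqref{eq:absys} has $O(V^{4+\epsilon})$ solutions in any $V$-class $\{a+Vj\colon0\leq j<V\}$.

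For each $0\leq u<V$, a solution can be written as $k_i=a+Vu+Vj_i$ with $\abs{j_i}<V$. So it suffices to show that there are $O(V^{5+\epsilon})$ such pairs $(\mathbf j,u)$. By the binomial series they satisfy $N_1=0$ and
\begin{equation}\label{eq:shift}
N_2-\frac{VN_3}{2(a+Vu)}+\frac{5V^2N_4}{16a^2}\equiv0\bmod V^3 .
\end{equation}
Fix $\delta=(N_3,V)$. Reducing modulo $V^2$ gives $2aN_2\equiv VN_3\bmod V^2$. Thus $N_2$ is a multiple of $V\delta$ and takes $O(V/\delta)$ values. Each of these determines $N_3$ modulo $V$. By Lemma~\ref{lm:BI} and (b) there are $O(V^{5+\epsilon}/\delta)$ choices for $\mathbf j$. For each of them \eqref{eq:shift} determines $u$ modulo $V/\delta$, which leaves at most $\delta$ values of $u$.
\end{proof}

\subsection{Sums over close pairs}\label{sec:pairs}

For a $D$-class $C$ and $D\leq U<Y$ put
\[
\Delta_U=\sum W_kW_{k'}^{-1},\qquad\tilde\Delta_U=\sum W_{k'}^{-1}W_k ,
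\]
both sums being over $k,k'\in C$ with $\abs{k-k'}_l=1/U$.

\begin{lemma}\label{lm:pairs}
For $D\leq D'\leq\min(U,V)$ we have
\begin{align}
\|\Delta_U\|_4^4+\|\tilde\Delta_U\|_4^4&\ll\left(\frac YD\right)^4\frac D{D'}J(D'),\label{eq:flat}\\
\|\Delta_U\|_4^4&\ll Y^\epsilon\left(\frac YD\right)^4\left(\frac D{D'}\right)^2\left(1+D'\sqrt{\frac U{Q_2}}\right)J(D').\label{eq:cone}
\end{align}
\end{lemma}
\begin{proof}
Split $\Delta_U$ or $\tilde\Delta_U$ into $D'/D$ pieces $F_r$ according to $r=r_k\bmod D'$. By \eqref{eq:pairs}, the piece $F_r$ is supported on the set
\[
\abs\eta_l=1/U,\qquad h\equiv2r\eta\bmod UD' .
\]
These sets are disjoint, and each is the difference of two nested subgroups of $\mathcal H$. By (c) the corresponding projections have norm at most $2$ for every $\|\cdot\|_p$. Interpolating between orthogonality at $p=2$ and the triangle inequality at $p=\infty$, we get
\[
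\Big\|\sum_rF_r\Big\|_4^4\leq4(D'/D)^2\sum_r\|F_r\|_4^4 .
\]
By (a) we have $\|F_r\|_4^4\leq(Y/D')^4J(D')$. This proves \eqref{eq:flat}.

For \eqref{eq:cone} choose $\Lambda\asymp Y^\epsilon$ with $\Lambda\geq l$. At the cost of a factor $\Lambda^8$ we may restrict to pairs with $r_k-r_{k'}\equiv\eta_0\bmod U\Lambda^2$ for a fixed $\eta_0$. Let $\Delta$ be such a restricted sum over a $D_1$-class, and suppose that
\begin{equation}\label{eq:cond}
D_1\Lambda\leq\min\left(D',\sqrt{Q_2/U}\right).
\end{equation}
Let $\Delta^{(a)}$ be the parts of $\Delta$ that belong to the $\Lambda$ subclasses modulo $D_1\Lambda$. We claim that
\begin{equation}\label{eq:step}
\|\Delta\|_4^4\leq2\Lambda^2\max_a\|\Delta^{(a)}\|_4^4 .
\end{equation}

The left hand side counts the solutions of $g_1g_2^{-1}g_3g_4^{-1}=1$ in $\mathcal H$, where the $g_i$ are terms of $\Delta$. Let $\eta_i,\sigma_i$ be their parameters in \eqref{eq:pairs}, and put $s_i=\sigma_i-\sigma_2\in D_1\Z_l$. The three coordinates show that $\sum(-1)^i\eta_i$ and $\sum(-1)^i\eta_is_i$ are divisible by $Q_1$, and that
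\[
\sum_i(-1)^i\left(\frac{\eta_is_i^2}4-\frac{\eta_i^3}{12}\right)+\frac12\Big(\eta_1s_1(\eta_3-\eta_2)-\eta_3s_3(\eta_1-\eta_2)\Big)\equiv0\bmod Q_2 .
\]
Reduce this modulo $UD_1^2\Lambda^2$. Since $D_1\mid U$, the cubes cancel and the last bracket vanishes. We may replace each remaining $\eta_i$ by $\eta_0$. Treating $\sum(-1)^i\eta_is_i$ in the same way, we find
\[
s_1+s_3\equiv s_4\bmod D_1\Lambda^2,\qquad s_1^2+s_3^2\equiv s_4^2\bmod D_1^2\Lambda^2 .
\]
Hence $D_1^2\Lambda^2\mid s_1s_3$. Modulo $D_1\Lambda$ we thus have either $\sigma_1\equiv\sigma_2$ and $\sigma_3\equiv\sigma_4$, or $\sigma_2\equiv\sigma_3$ and $\sigma_4\equiv\sigma_1$. As $\sigma\equiv2r_k\bmod D_1\Lambda$, this gives
\[
\|\Delta\|_4^4\leq\Big\|\sum_a\Delta^{(a)}\Delta^{(a)*}\Big\|_2^2+\Big\|\sum_a\Delta^{(a)*}\Delta^{(a)}\Big\|_2^2 ,
\]
and \eqref{eq:step} follows from the triangle inequality.

Starting from $D_1=D$, we apply \eqref{eq:step} until \eqref{eq:cond} fails. This takes $O(1/\epsilon)$ steps. For the final value of $D_1$, (a) and \eqref{eq:flat} give
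\[
\|\Delta_U\|_4^4\ll\Lambda^8\left(\frac{D_1}D\right)^2\left(\frac Y{D_1}\right)^4\frac{D_1}{D'}J(D')=\Lambda^8\left(\frac YD\right)^4\frac{D^2}{D_1D'}J(D').
\]
Since \eqref{eq:cond} fails for this $D_1$, we obtain \eqref{eq:cone}.
\end{proof}

\subsection{Bringing in the area}\label{sec:area}

Put $\mathcal T(D)=1+V\sqrt{D/Q_2}$.

\begin{lemma}\label{lm:area}
We have $J(D)\ll Y^\epsilon\mathcal T(D)$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the maximum of $J(D)/\mathcal T(D)$. Choose $D$ and a $D$-class $C$ where it is attained, and put
\[
\mathcal B=\|A_C\|_8^8=(Y/D)^4\,\mathcal C\,\mathcal T(D).
\]
Fix $\delta>0$, and let $K\asymp Y^\delta$ and $\Lambda=K^{27}$. Take $\epsilon$ small in terms of $\delta$. It suffices to show that $\mathcal C\geq\Lambda^2$ is impossible for large $Y$, so assume that it holds. If $\Lambda D>V$ or $\Lambda D^3>Q_2$, then Lemma~\ref{lm:abelian} gives $\mathcal C\ll Y^\epsilon\Lambda$. Hence $\Lambda D\leq V$ and $\Lambda D^3\mid Q_2$.

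\emph{Square functions.} Let $b\in\{K,\Lambda\}$. Write $A_C=\sum_aA_a$ according to the $bD$-classes in $C$, and put
\[
G_b=\sum_aA_aA_a^*=\frac YD+\sum_{U\geq bD}\Delta_U,\qquad\tilde G_b=\sum_aA_a^*A_a=\frac YD+\sum_{U\geq bD}\tilde\Delta_U .
\]
For $U\leq V$, Lemma~\ref{lm:abelian} and the definition of $\mathcal C$ give
\begin{equation}\label{eq:JU}
\left(1+\sqrt{U^3/Q_2}\right)J(U)\ll Y^\epsilon(1+\mathcal C)\,\mathcal T(U).
\end{equation}
Also $\mathcal T(U)\leq(U/D)^{1/2}\mathcal T(D)$. We bound $\Delta_U$ by \eqref{eq:cone} with $D'=U$ if $U\leq V$, and by \eqref{eq:flat} with $D'=V$ otherwise. We bound $\tilde\Delta_U$ by \eqref{eq:flat} with $D'=bD$. As $\mathcal C\geq b^2$, this yields
\begin{equation}\label{eq:G}
\tau(G_b^4)\ll Y^\epsilon b^{-\frac32}\mathcal B,\qquad\tau(\tilde G_b^4)\ll Y^\epsilon b^{-\frac12}\mathcal B .
\end{equation}

Next consider
\[
\Pi_b=\sum_{a_1,\dots,a_4}\|A_{a_1}^*A_{a_2}A_{a_3}^*A_{a_4}\|_2^2=\sum_{a,a'}\tau(G_bA_aA_{a'}^*G_bA_{a'}A_a^*)=\Big\|\sum_aA_a^*G_bA_a\Big\|_2^2 .
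\]
For Hermitian $G$ one has $2\tau(GHGH^*)\leq\tau(G^2HH^*)+\tau(G^2H^*H)$. Therefore $\Pi_b\leq\sum_a\tau(G_b^2A_a\tilde G_bA_a^*)$. Let $e_x$ and $\tilde e_y$ be the spectral projections of $G_b$ and $\tilde G_b$, and put $w(x,y)=\sum_a\tau(e_xA_a\tilde e_yA_a^*)\geq0$. Then $\sum wx^3=\tau(G_b^4)$ and $\sum wy^3=\tau(\tilde G_b^4)$. So H\"older's inequality and \eqref{eq:G} give
\begin{equation}\label{eq:Pi}
\Pi_b\leq\sum_{x,y}w(x,y)x^2y\leq\tau(G_b^4)^{\frac23}\tau(\tilde G_b^4)^{\frac13}\ll Y^\epsilon b^{-\frac76}\mathcal B .
\end{equation}

\emph{Words of length four.} We have $\mathcal B=\|(A_C^*A_C)^2\|_2^2$, and $(A_C^*A_C)^2$ is the sum of the words
\[
W_{k_1}^{-1}W_{k_2}W_{k_3}^{-1}W_{k_4}=(h,\eta,z),\qquad k_i\in C .
\]
Write $r_{k_i}=r+Dj_i$ with a fixed $r$, and put $d_i=j_{i+1}-j_i$. From \eqref{eq:pairs} one finds
\[
\eta=D\eta_0,\qquad h-2r\eta=D^2h_0,\qquad z+\eta^3/6=-D^3z_0,
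\]
where
\begin{equation}\label{eq:inv}
\eta_0=d_1+d_3,\qquad h_0=2d_2d_3+\eta_0(2j_2+d_3-d_1),\qquad z_0=d_1d_2d_3 .
\end{equation}
Since $\Lambda D^3\mid Q_2$, the image of the word in $\mathcal H$ determines $(\eta_0,h_0,z_0)$ modulo $\Lambda$. Call a word \emph{narrow} if $K^2$ divides both $\eta_0$ and $h_0$, and \emph{broad} otherwise.

For a narrow word we have $K^2\mid d_2d_3$. So modulo $K$ either $j_1\equiv j_2$ and $j_3\equiv j_4$, or $j_2\equiv j_3$ and $j_4\equiv j_1$. By (a), \eqref{eq:G} and \eqref{eq:Pi}, the sum of the narrow words has squared $L^2$-norm
\[
\ll\|\tilde G_K^2\|_2^2+\Pi_K\ll Y^\epsilon K^{-\frac12}\mathcal B .
\]

We claim that a broad value of $(\eta_0,h_0,z_0)$ modulo $\Lambda$ is taken by only $O(K^4\Lambda\log\Lambda)$ quadruples $(j_1,\dots,j_4)$ modulo $\Lambda$.

Suppose first that $K^2\nmid\eta_0$. Then $d_1$ determines $d_3$, and one of the two is not divisible by $K^2$. The value of $z_0$ leaves at most $(d_1d_3,\Lambda)\leq K^2((d_1,\Lambda)+(d_3,\Lambda))$ choices for $d_2$. The value of $h_0$ then leaves at most $K^2$ choices for $j_2$. Summing over $d_1$ proves the claim in this case.

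Suppose now that $K^2\mid\eta_0$ and $K^2\nmid h_0$. Fix $j_2$. By \eqref{eq:inv},
\[
2\eta_0d_1^2+(h_0-2\eta_0j_2-\eta_0^2)d_1\equiv2z_0\bmod\Lambda .
\]
The difference quotients of the left hand side are congruent to $h_0$ modulo $K^2$, so there are at most $K^2$ solutions $d_1$. As $K^2\nmid d_3$, the value of $h_0$ leaves at most $K^2$ choices for $d_2$. This proves the claim.

The sum of the broad words is a sum of products $A_{a_1}^*A_{a_2}A_{a_3}^*A_{a_4}$ over certain quadruples of $\Lambda D$-classes. By the claim, each element of $\mathcal H$ occurs in $O(K^4\Lambda\log\Lambda)$ of these products. By the Cauchy--Schwarz inequality and \eqref{eq:Pi}, this sum has squared $L^2$-norm
\[
\ll K^4\Lambda(\log\Lambda)\,\Pi_\Lambda\ll Y^\epsilon K^4\Lambda^{-\frac16}\mathcal B=Y^\epsilon K^{-\frac12}\mathcal B .
\]
Altogether $\mathcal B\ll Y^\epsilon K^{-1/2}\mathcal B$, which is false for large $Y$.
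\end{proof}

\subsection{Completing the proof}

\begin{prop}\label{pr:count}
For all powers $Q_2\leq Q_1$ of $l$ we have
\[
\mathcal N(Q_1,Q_2)\ll Y^{4+\epsilon}\left(1+\frac{V^5}{Q_1}\right)\left(P^{-2}+Q_2^{-\frac12}\right).
\]
\end{prop}
\begin{proof}
Take $D=l$ and $C=\mathcal K$, and put $\Psi=\sum_{U\geq P}\Delta_U$. If $Q_1\geq V^5$, then $\mathcal N(Q_1,Q_2)=\|\Psi\|_4^4$. For $P\leq U\leq V$ we use \eqref{eq:cone} with $D'=U$, together with \eqref{eq:JU} and Lemma~\ref{lm:area}. Since $V=P^{3/2}$, this gives
\[
\|\Delta_U\|_4^4\ll Y^{4+\epsilon}U^{-2}\mathcal T(U)\leq Y^{4+\epsilon}\left(P^{-2}+Q_2^{-\frac12}\right).
\]
For $V<U<V^2$ we use \eqref{eq:cone} with $D'=V$ and obtain $Y^{4+\epsilon}(V^{-2}+Q_2^{-1/2})$. The proposition follows in this case.

If $Q_1<V^5$, we work in the group $\mathcal H$ attached to $(V^5,Q_2)$. Then $\mathcal N(Q_1,Q_2)$ is a sum of $V^5/Q_1$ coefficients of $\Psi^4$, and we conclude by (b).
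\end{proof}

We insert Proposition~\ref{pr:count} in Lemma~\ref{lm:walks}. By \eqref{eq:par} we have $E\gg P^4$, and
\[
\mathcal M\ll q^\epsilon\frac YP\left(1+\frac q{R^3P^4}\right)\left(1+\frac{V^5}{R^2P}\right)\left(P^{-2}+E^{-\frac12}\right)\ll q^\epsilon\left(\frac{R_0}R\right)^5 .
\]
Therefore
\[
T\ll q^\epsilon R^2YP^2\left(\frac{R_0}R\right)^{\frac58}\leq q^\epsilon R^2YP^2\left(\frac{R_0}R\right)^{\frac32}\asymp q^\epsilon Y\sqrt{qR}.
\]
Proposition~\ref{pr:summary} and \eqref{eq:par} now give $\abs S^2\ll Z^4Mq^{\frac{36}{55}+\epsilon}$. This proves Theorem~\ref{th:2}.

To deduce Theorem~\ref{th:1} we may assume $\abs t\leq q$, since otherwise the convexity bound is stronger. Let $\pi$ be generated by $f$. As $n$ is large, $L(s,\chi\otimes f)$ has the coefficients $\lambda_\pi(m)\chi(m)$ and the conductor $N_0q^2$. By the approximate functional equation and a dyadic partition of unity, $L(\frac12+it,\chi\otimes f)$ is bounded, up to a negligible error, by $O(\log q)$ terms $M^{-1/2}\abs S$ with $Z=1+\abs t$. Theorem~\ref{th:2} applies to each of them.

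\appendix

\section{An eighth moment estimate}

Here we prove the $l$-adic analogue of the estimate of Bombieri and Iwaniec \cite{BI} that was used in Lemma~\ref{lm:abelian}. The argument is a short instance of efficient congruencing, compare \cite{Wo}.

\begin{lemma}\label{lm:BI}
Let $L$ be a power of $l$. The number of $\mathbf j\in\Z^8$ with $\abs{j_i}\leq L$, $N_1=N_2=0$ and $L\mid N_3$ is $O(L^{4+\epsilon})$.
\end{lemma}
\begin{proof}
The system is invariant under translations. For a power $L'\leq L$ of $l$, consider the solutions of $N_1=N_2=0$ and $L'\mid N_3$ with $\abs{j_i}\leq2L$. Restrict $j_1,\dots,j_6$ to one class modulo $l$ and $j_7,j_8$ to a different one, and let $\mathcal I(L,L')$ be the largest resulting count. We first show that
\begin{equation}\label{eq:bil}
\mathcal I(L,L)\ll L^{4+\epsilon}.
\end{equation}

Define $\mathcal I_b$ like $\mathcal I(L,L)$, but with $j_1,\dots,j_6$ confined to one class $a$ modulo a power $b$ of $l$. For such a solution,
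\[
(j_7-a)^3\equiv(j_8-a)^3\bmod\min(b^3,L).
\]
The numbers $j_7-a$ and $j_8-a$ are units and are congruent modulo $l$. Hence
\begin{equation}\label{eq:78}
j_7\equiv j_8\bmod\min(b^3,L)/l .
\end{equation}

Suppose that $b^3\leq L$. By \eqref{eq:78}, the integers $x_i=(j_i-a)/b$ for $i\leq6$ satisfy
\[
\sum(-1)^ix_i\equiv\sum(-1)^ix_i^2\equiv0\bmod b/l .
\]
Lemma~\ref{lm:dec} with $p=6$ gives $\mathcal I_b\ll\Lambda^{3+\epsilon}\mathcal I_{b\Lambda}$, where $\Lambda$ is the largest power of $l$ with $\Lambda^2\leq b/l$.

Choose $b_0\geq l^3$ with $b_0\asymp L^\epsilon$. H\"older's inequality gives $\mathcal I(L,L)\leq b_0^6\mathcal I_{b_0}$. After $O_\epsilon(1)$ steps we reach $\mathcal I(L,L)\ll L^\epsilon b^3\mathcal I_b$ for some $L^{1/3}<b\ll L^{1/2}$. Now \eqref{eq:78} leaves $O(L)$ choices for $(j_7,j_8)$. For each of them, (b) and the classical bound for the quadratic Vinogradov system leave $O((L/b)^{3+\epsilon})$ choices for $j_1,\dots,j_6$. This proves \eqref{eq:bil}. By (b) we also get $\mathcal I(L,L')\ll(L/L')L^{4+\epsilon}$.

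We return to the lemma. There are $O(L)$ tuples whose entries are all congruent modulo $L$. For any other solution let $D<L$ be the largest power of $l$ modulo which all entries agree. Write $j_i=a+Dj_i'$ with $0\leq a<D$. Then $\mathbf j'$ solves the same system with $\abs{j_i'}\leq2L/D$ and with the modulus $L'=\max(1,L/D^3)$.

No class modulo $l$ contains all eight $j_i'$, and because $N_1=0$ none contains exactly seven. Write the count as a mean value of exponential sums and apply the inequality of arithmetic and geometric means. This bounds the number of $\mathbf j'$ by
\[
O\left(\mathcal I(L/D,L')\right)=O\left(D^2(L/D)^{4+\epsilon}\right).
\]
Summing over $a$ and $D$ completes the proof.
\end{proof}

\end{document}
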